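\documentclass[11pt]{amsart}
\usepackage{amssymb}

\parskip=\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\di}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Proper holomorphic images of Euclidean spaces]
{Noncontractible proper holomorphic images of complex Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex manifold which is the image of $\C^N$ under a proper holomorphic map need not be biholomorphic to $\C^N$, and need not even be contractible. In every dimension $N\ge 53$ we find infinitely many such manifolds of different homotopy types, all of them smooth algebraic hypersurfaces in $\C^{N+1}$.
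\end{abstract}
\maketitle

\section{Introduction}
Let $\pi\colon\C^N\to Y$ be a proper holomorphic map onto a complex manifold $Y$. Such a map is a finite branched covering, and one may ask whether $Y$ must be biholomorphic to $\C^N$, or at least contractible. For $N=1$ the answer is affirmative by uniformization. In any dimension, the reduced integral homology of $Y$ is annihilated by the degree of $\pi$ (Remark \ref{transfer}), so $Y$ has the rational homology of a point.

Our main result, proved in \S 2, gives a negative answer to both questions.

\begin{theorem}
\label{main}
For every $N\ge 53$ and every odd integer $n\ge 5$ there exist a smooth, simply connected, algebraic hypersurface $Y\subset \C^{N+1}$ and a proper surjective holomorphic map $\pi\colon \C^N\to Y$ of degree $n^2$ such that
\[
	\wt H_i(Y;\Z)\cong
	\begin{cases} \Z/n & \text{if } i=18,19,\\ 0 & \text{otherwise.}\end{cases}
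\]
\end{theorem}

\begin{corollary}
For each $N\ge 53$, the complex manifolds which are proper holomorphic images of $\C^N$ represent infinitely many homotopy types.
\end{corollary}

The earlier results in this area are affirmative ones. Lazarsfeld \cite{Laz} proved the conjecture of Remmert and Van de Ven that a smooth projective image of $\mathbb{P}^N$ of positive dimension is isomorphic to $\mathbb{P}^N$. A smooth surface which is the image of $\C^2$ under a finite algebraic morphism is isomorphic to $\C^2$; see Miyanishi \cite{Miy} and Gurjar \cite{Gur}. If $\pi$ is the quotient map of a finite group action, then $Y$ is contractible by the finite group case of the Conner conjecture (see Oliver \cite{Oli}). The works closest to our problem are those of Gurjar \cite{Gur} and Kumar \cite{Kum}, who studied the topology of affine varieties and Stein spaces dominated by $\C^N$ without a group action. To our knowledge, no smooth proper holomorphic image of $\C^N$ other than $\C^N$ has appeared in the literature. Our construction of $\pi$ is transcendental, and it does not decide the corresponding question for finite algebraic morphisms.

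The main step is to extend one particular unbranched covering to a branched covering of Euclidean spaces, without creating additional sheets. Fix an odd integer $n\ge 5$, put $\zeta=e^{2\pi i/n}$, and let $D\subset U(2)$ be the dihedral group of order $2n$ generated by
\[
	\rho=\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad
	\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The quotients by right multiplication
\begin{equation}
\label{Z}
	Z=GL_2(\C)/D,\qquad Z^\sharp=GL_2(\C)/\langle\sigma\rangle
\end{equation}
are smooth affine fourfolds, and $Z^\sharp\to Z$ is an irregular covering with $n$ sheets.

\begin{theorem}
\label{extension}
Suppose that $Z$ is embedded in $\C^m$ as a closed complex submanifold. There is a proper holomorphic map
\[
	\varphi\colon \C^m\times\C^2\to\C^m\times\C^2,\qquad
	\varphi(p,x)=\bigl(p,P(p,x)\bigr),
\]
which is locally biholomorphic at every point of $Z'=\varphi^{-1}(Z\times\{0\})$, and such that the covering $Z'\to Z$ is isomorphic to the disjoint union of $n$ copies of $Z^\sharp\to Z$.
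\end{theorem}

Here is how the two theorems are related. The manifold $Z$ carries a local system which has nonzero homology, but whose pullback to $Z^\sharp$ has none. We write down a hypersurface $Y_0$ whose reduced homology is, up to a shift, the homology of this local system. The preimage $X$ of $Y_0$ under $\varphi\times\mathrm{id}$ is then contractible. In \S 3 we show that the product of $X$ with a Euclidean space is Euclidean. Theorem \ref{extension} is proved in \S 4 by describing the covering with a pair of binary forms and extending this pair from $Z$ to $\C^m$. The topological obstructions are removed with the help of Segal's theorem on spaces of rational functions \cite{Seg}.

We shall use the Oka principle in the following form. Call a complex manifold $E$ {\em flexible} if finitely many $\C$-complete holomorphic vector fields span its tangent space at every point. Complex homogeneous manifolds are flexible. Composing the flows gives a dominating spray on $E$, so the following hold for every Stein manifold $S$ (Gromov \cite{Gro}, Forstneri\v c and Prezelj \cite{FP}; see \cite[Theorem 5.4.4]{For}).
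\begin{itemize}
\item[(O1)] Every continuous map $S\to E$ is homotopic to a holomorphic map. Homotopic holomorphic maps are homotopic through holomorphic maps.
\item[(O2)] A holomorphic map from a closed complex submanifold of $S$ to $E$ extends holomorphically to $S$ if it extends continuously.
\end{itemize}
The monograph \cite{For} is also our reference for Stein manifolds and for Anders\'en--Lempert theory. Homology has integer coefficients unless others are indicated.

\section{Hypersurfaces with torsion in homology}
We begin with hypersurfaces whose equation is affine in some of the variables. Their topology is familiar from the theory of affine modifications; compare Kaliman and Zaidenberg \cite{KZ}.

\begin{lemma}
\label{hypersurface}
Let $A\subset\C^m$ be a closed complex submanifold of pure codimension $c\ge1$ which is the common zero set of $f_1,\ldots,f_k\in\cO(\C^m)$. Let $e\in\cO(\C^m)$ be such that $0$ is a regular value of $e|_A$, and set
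\[
	g(z,w)=\sum_{j=1}^k w_jf_j(z)+e(z),\qquad (z,w)\in\C^m\times\C^k.
\]
Then $dg$ has no zeros on $\Sigma=\{g=0\}$, and
\[
	\wt H_i(\Sigma)\cong H_{i+1-2c}\bigl(A,A\cap\{e=0\}\bigr)\quad\text{for all } i.
\]
\end{lemma}

\begin{proof}
Write $E=\C^{m+k}$ and $S=A\times\C^k$. Outside $S$ we have $d_wg\ne0$, while $g=e$ on $S$. Hence $dg\neq0$ on $\Sigma$, and $\Sigma$ is transverse to $S$.

Over $\C^m\setminus A$ the set $\Sigma\setminus S$ is a bundle of affine hyperplanes in $E\setminus S$. It is therefore a deformation retract of $E\setminus S$. By transversality, $S$ has a smooth tubular neighborhood whose intersection with $\Sigma$ is its part over $S\cap\Sigma$. Excision and the Thom isomorphism give the exact sequence
\[
	H_j(E\setminus S,\Sigma\setminus S)\to H_j(E,\Sigma)\to
	H_{j-2c}(S,S\cap\Sigma)\to H_{j-1}(E\setminus S,\Sigma\setminus S),
\]
in which the outer groups vanish. Finally, $H_{i+1}(E,\Sigma)\cong\wt H_i(\Sigma)$, and the pair $(S,S\cap\Sigma)$ is the product of $(A,A\cap\{e=0\})$ with $\C^k$.
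\end{proof}

Next we describe the topology of the manifolds (\ref{Z}). The formula $\delta(gD)=(\det g)^2$ defines a regular function $\delta\colon Z\to\C^*$; we use the same letter for its pullback to $Z^\sharp$. By the polar decomposition, $Z$ and $Z^\sharp$ deformation retract onto
\[
	M=U(2)/D,\qquad M^\sharp=U(2)/\langle\sigma\rangle.
\]
Identify $U(2)$ with $S^3\times S^1$ by sending a matrix to its first row $z$ and its determinant $\lambda$. Then
\begin{equation}
\label{action}
	(z,\lambda)\cdot\gamma=(z\gamma,\lambda\det\gamma)\quad(\gamma\in D),
	\qquad \delta=\lambda^2.
\end{equation}
Thus $\delta\colon M^\sharp\to S^1$ is a bundle with fiber $S^3$, and $\delta\colon M\to S^1$ is a bundle whose fiber is the lens space $L=S^3/\langle\rho\rangle$. In both cases the monodromy $\tau$ is induced by $(z_1,z_2)\mapsto(z_2,z_1)$. It preserves orientation, so it acts trivially on $H_0$ and $H_3$ of the fiber. Since $\sigma\rho\sigma^{-1}=\rho^{-1}$, it acts by $-1$ on $H_1(L)=\Z/n$. Also, $H_2(L)=0$.

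\begin{lemma}
\label{twisted}
Put $e(p,y)=y_1^2+y_2^n-\delta(p)$ for $y\in\C^2$. Then
\begin{itemize}
\item[(i)] $H_i\bigl(Z^\sharp\times\C^2,\{e=0\}\bigr)=0$ for all $i$;
\item[(ii)] $H_i\bigl(Z\times\C^2,\{e=0\}\bigr)$ is isomorphic to $\Z/n$ for $i=3,4$, and vanishes for all other $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Each pair is the pullback by $\delta$ of a locally trivial bundle of pairs over $\C^*$ with fiber $(\C^2,F)$, where $F=\{y_1^2+y_2^n=1\}$. By the theorem of Brieskorn and Pham \cite[\S 9]{Mil}, $F$ is homotopy equivalent to the join of the square roots and the $n$-th roots of unity, and the monodromy rotates both factors. Hence $H_*(\C^2,F)$ is concentrated in degree $2$, where it is the free abelian group
\[
	\Lambda=\Z[t]/(1+t+\cdots+t^{n-1})
\]
with monodromy $\mu=-t$. The groups in (i) and (ii) are therefore $H_{i-2}(M^\sharp;\Lambda)$ and $H_{i-2}(M;\Lambda)$, with the local system pulled back from $S^1$ by $\delta$.

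The Wang sequence expresses these groups through the kernels and cokernels of $\tau_*\otimes\mu-1$ on $H_q(S^3)\otimes\Lambda$, respectively on $H_q(L)\otimes\Lambda$. For $q=0,3$ this map is multiplication by $-(1+t)$ on $\Lambda$. It is invertible, because $1+t+\cdots+t^{n-1}$ takes the value $1$ at $t=-1$. This proves (i).

In (ii) there remains $q=1$, where the map is multiplication by $t-1$ on $\Lambda/n\Lambda$. Its cokernel is $H_1(M;\Lambda)$ and its kernel is $H_2(M;\Lambda)$. Tensoring the exact sequence
\[
	0\longrightarrow\Lambda\xrightarrow{\ t-1\ }\Lambda\longrightarrow\Z/n\longrightarrow0
\]
with $\Z/n$ shows that both are isomorphic to $\Z/n$.
\end{proof}

The next lemma is well known; see \cite{KZ} and Kaliman and Kutzschebauch \cite{KK}.

\begin{lemma}
\label{suspension}
If $h\in\cO(\C^l)$ has nonempty zero set and $dh$ does not vanish on it, then
\[
	X=\{(q,u,v)\in\C^l\times\C\times\C\colon uv=h(q)\}
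\]
is a flexible, simply connected manifold.
\end{lemma}

\begin{proof}
With $h_j=\di h/\di q_j$, the vector fields
\[
	\xi_j=u\di_{q_j}+h_j\di_v,\qquad v\di_{q_j}+h_j\di_u,\qquad u\di_u-v\di_v
\]
are complete and tangent to $X$. They span $TX$ wherever $(u,v)\ne(0,0)$. The time one map of $\xi_j$ sends $(q,0,0)\in X$ to $(q,0,h_j(q))$, and $h_j(q)\neq0$ for some $j$. So these fields and their pullbacks by the $l$ time one maps span $TX$ everywhere.

The set $\{u\ne0\}\cong\C^l\times\C^*$ is the complement of a divisor in $X$. Hence $X$ is connected, and $\pi_1(X)$ is generated by the loop $(q_0,e^{i\theta},0)$, where $h(q_0)=0$. This loop bounds a disc in $\{q_0\}\times\C\times\{0\}\subset X$.
\end{proof}

\smallskip
{\em Proof of Theorem \ref{main}.}
Being a smooth affine fourfold, $Z$ has a closed algebraic embedding in $\C^9$. By Kronecker's theorem its image is the common zero set of ten polynomials $f_1,\ldots,f_{10}$. Extend $\delta$ to a polynomial on $\C^9$. On $\C^{27}$ we use the coordinates
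\[
	(p,a,y,u,v,w)\in\C^9\times\C^2\times\C^2\times\C\times\C\times\C^{12},
\]
and we let $Y_0\subset\C^{27}$ be the algebraic hypersurface
\begin{equation}
\label{Y0}
	uv+\sum_{j=1}^{10}w_jf_j(p)+w_{11}a_1+w_{12}a_2+y_1^2+y_2^n-\delta(p)=0.
\end{equation}
Let $\varphi$ be given by Theorem \ref{extension} with $m=9$. Set
\[
	\Phi=\varphi\times\mathrm{id}_{\C^{16}}\colon\C^{27}\to\C^{27},
	\qquad X=\Phi^{-1}(Y_0).
\]
The equation of $X$ is obtained from (\ref{Y0}) by the substitution $a=P(p,x)$.

Both equations are affine in $(v,w)$. In the space $\C^{14}$ of the remaining variables, the coefficients of $v,w_1,\ldots,w_{12}$ have the common zero sets
\[
	A=(Z\times\{0\})\times\C^2\times\{0\},\qquad
	A'=Z'\times\C^2\times\{0\},
\]
respectively. These are closed submanifolds of codimension $8$. As $\delta\neq0$ on $Z$, every zero of $e=y_1^2+y_2^n-\delta(p)$ on $A$ or $A'$ has $y\ne0$, and hence $d_ye\ne0$ there. Lemma \ref{hypersurface} shows that $Y_0$ and $X$ are smooth and that
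\begin{align*}
	\wt H_i(Y_0)&\cong H_{i-15}\bigl(Z\times\C^2,\{e=0\}\bigr),\\
	\wt H_i(X)&\cong H_{i-15}\bigl(Z'\times\C^2,\{e=0\}\bigr).
\end{align*}
By Lemma \ref{twisted}, the first group is $\Z/n$ for $i=18,19$ and zero otherwise. The second one is always zero, since $Z'$ consists of copies of $Z^\sharp$ over $Z$.

Both hypersurfaces have the form $uv=h$. The function $h$ has zeros, since $e$ has zeros on $A$ and on $A'$. The first assertion of Lemma \ref{hypersurface}, at the points with $u=v=0$, says that $dh\ne0$ on $\{h=0\}$. By Lemma \ref{suspension}, $X$ and $Y_0$ are flexible and simply connected. In particular $X$ is contractible, and Lemma \ref{stable} below gives a biholomorphism $X\times\C^{27}\cong\C^{53}$.

The map $\Phi\colon X\to Y_0$ is proper and surjective. Its degree is $n^2$, because a point of $Y_0$ with $(p,a)\in Z\times\{0\}$ has $n^2$ preimages and $\Phi$ is locally biholomorphic at each of them. For $N\ge53$ the map
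\[
	\pi\colon\C^N\cong X\times\C^{N-26}\xrightarrow{\ \Phi\times\mathrm{id}\ }
	Y_0\times\C^{N-26}=:Y
\]
has all the required properties.
\qed

\section{A stabilization lemma}
This section supplies the biholomorphism used at the end of \S 2.

\begin{lemma}
\label{stable}
If $X$ is a contractible, flexible, closed complex submanifold of $\C^k$ of positive dimension, then $X\times\C^k$ is biholomorphic to $\C^N$, where $N=\dim X+k$.
\end{lemma}

A Stein manifold $W$ has the {\em density property} if the Lie algebra generated by its complete holomorphic vector fields is dense in the space of all holomorphic vector fields \cite{Var}. A Stein open set $\Omega\subset W$ is {\em Runge} if $\cO(W)$ is dense in $\cO(\Omega)$. Let $\B_r$ denote the open ball of radius $r$ about $0\in\C^N$, where $N=\dim W\ge2$.

\begin{definition}
A {\em Runge ball} in $W$ is an injective holomorphic map $\B_r\to W$ with Runge image.
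\end{definition}

Restrictions of a Runge ball to smaller concentric balls are again Runge balls. We need two approximation theorems.
\begin{itemize}
\item[(A1)] Every Runge ball in $\C^N$ is a locally uniform limit of automorphisms of $\C^N$ (Anders\'en and Lempert \cite{AL}).
\item[(A2)] Let $W$ be a Stein manifold with the density property, and let $\Psi_t\colon\Omega\to W$ be a smooth isotopy of injective holomorphic maps with Runge images which starts at the inclusion of $\Omega\subset W$. Then every $\Psi_t$ is a locally uniform limit of automorphisms of $W$ (Forstneri\v c and Rosay \cite{FR}, Varolin \cite{Var}; see \cite[\S 4.10]{For}).
\end{itemize}

\begin{proof}[Proof of Lemma \ref{stable}]
Set $W=X\times\C^k$.

{\em Step 1: $W$ has the density property.}
This is a bracket computation of the kind used in \cite{Var,KK}. Write $W=X'\times\C$, where $X'=X\times\C^{k-1}$, and let $t$ be the last coordinate. Choose finitely many complete fields $V_i$ spanning $TX'$. For $f\in\cO(X')$, $j\ge0$ and $V=V_i$, the fields $f\di_t$, $tf\di_t$ and $t^jV$ are complete on $W$. So the Lie algebra $\mathfrak g$ generated by complete fields contains
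\[
	[f\di_t,t^{j+1}V]-[tf\di_t,t^jV]=ft^jV.
\]
For $f,g\in\cO(X')$ it therefore also contains
\[
	jfgt^{j-1}V-[f\di_t,gt^jV]=g\,V(f)\,t^j\di_t .
\]
When $f$ runs through the coordinate functions of an embedding of $X'$, the functions $V_i(f)$ have no common zero. By Cartan's Theorem B they generate the unit ideal, and the $V_i$ generate the $\cO(X')$-module of vector fields on $X'$. Thus $\mathfrak g$ contains every vector field on $W$ which is polynomial in $t$, and these are dense.

{\em Step 2: Fix $x_0\in X$. Any compact subset of $W$ can be mapped into any neighborhood of $(x_0,0)$ by an automorphism of $W$.}
Let $s\colon X\times\C^r\to X$ be the composition of the flows of $r$ complete fields spanning $TX$. Each $s(\cdot,t)$ is an automorphism of $X$, $s(x,0)=x$, and $\di_ts(x,0)$ is surjective. As $X$ is Stein, the kernel of $\di_ts(\cdot,0)$ has a holomorphic complement $E\subset X\times\C^r$. The map $(x,t)\mapsto(x,s(x,t))$ is biholomorphic from a neighborhood of the zero section of $E$ onto a neighborhood of the diagonal of $X\times X$. Its inverse gives a holomorphic $\C^r$-valued map $a$ near the diagonal with
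\[
	s\bigl(x,a(x,x')\bigr)=x'.
\]

Let $K\subset X$ be compact and $\cO(X)$-convex, and let $U$ be an open neighborhood of $x_0$. By (O1), the identity of $X$ is homotopic to the constant $x_0$ through holomorphic maps. Subdividing the homotopy, we get holomorphic maps $h_0=\mathrm{id},h_1,\ldots,h_l\equiv x_0$ such that each $a_j=a(h_{j-1},h_j)$ is defined near $K$. There we have $h_j=s(h_{j-1},a_j)$. By the Oka--Weil theorem and Cartan's extension theorem, $a_j$ can be approximated uniformly on $K$ by an entire map $A_j\colon\C^k\to\C^r$. For $\epsilon>0$ define automorphisms of $W$ by
\[
	\Theta_0(x,w)=(x,x+\epsilon w),\qquad
	\Theta_j(x,w)=\bigl(s(x,A_j(w)),w\bigr)\quad(1\le j\le l).
\]
If the approximations are close enough, $\Theta_l\circ\cdots\circ\Theta_1$ maps the compact set $\{(x,x)\colon x\in K\}$ into $U\times\C^k$. Given $R>0$, it follows that $\Theta_l\circ\cdots\circ\Theta_0$ maps $K\times\{|w|\le R\}$ into $U\times\C^k$ for small $\epsilon$. A linear contraction in $w$ completes Step 2.

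There is a Runge ball centered at $(x_0,0)$. Indeed, take a holomorphic map $W\to\C^N$ which vanishes and is locally biholomorphic at this point, and invert it on the corresponding component of the preimage of a small ball. By Step 2, every compact subset of $W$ lies in the image of a Runge ball.

{\em Step 3: $W\cong\C^N$.}
It is known that this follows from the density property and an exhaustion by Runge balls (see \cite{AFRW}); we include the argument.

First, a Runge ball $\psi\colon\B_1\to W$ is a locally uniform limit of Runge balls defined on $\B_R$, for any given $R>1$. To see this, apply (A2) to the isotopy $\psi(z)\mapsto\psi(tz)$, $1\le t\le R$, on $\psi(\B_{1/R})$. If $\Theta$ is an automorphism approximating its final map, then $z\mapsto\Theta(\psi(z/R))$ is a Runge ball on $\B_R$ which approximates $\psi$.

Now let $g\colon\B_r\to W$ be a Runge ball, let $r'<r''<r$, and let $K\subset W$ be compact. Choose a Runge ball $\psi\colon\B_1\to W$ whose image contains $K\cup g(\overline\B_{r''})$. Then $\psi^{-1}\circ g\colon\B_{r''}\to\C^N$ is a Runge ball, and by (A1) we can approximate it on $\overline\B_{r'}$ by an automorphism $\alpha$ of $\C^N$. Pick $\tilde r>r+1$ and $R$ with
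\[
	\overline\B_1\subset\alpha(\B_{\tilde r})\subset\B_R.
\]
Let $\tilde\psi\colon\B_R\to W$ be a Runge ball which is close to $\psi$ on a sufficiently large compact subset of $\B_1$. Then $\tilde\psi\circ\alpha\colon\B_{\tilde r}\to W$ is a Runge ball whose image contains $K$, and it can be made arbitrarily close to $g$ on $\overline\B_{r'}$.

Exhaust $W$ by compact sets $K_j$ and repeat this construction. We get Runge balls $g_j\colon\B_{r_j}\to W$ and increasing sequences of radii $\varrho_j<r_j'<r_j$ such that $\varrho_j\to\infty$, $K_j\subset g_j(\B_{\varrho_j})$, and $g_{j+1}$ is as close as we please to $g_j$ on $\overline\B_{r_j'}$. Any holomorphic map sufficiently close to $g_j$ on $\overline\B_{r_j'}$ is injective on $\B_{\varrho_j}$ and has $K_j$ in its image. Hence, for sufficiently good approximations, $g_j$ converges to a holomorphic bijection $\C^N\to W$.
\end{proof}

\section{Proof of Theorem \ref{extension}}
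A pair $T=(F,G)$ of binary forms of degree $n$ without a common zero in $\C^2\setminus\{0\}$ is a proper map $\C^2\to\C^2$. Let $\cR$ be the manifold of such pairs which satisfy $T(1,0)=(1,0)$. On setting the second variable equal to $1$, it becomes the space of coprime pairs of polynomials $F,G\in\C[z]$ with $F$ monic of degree $n$ and $\deg G<n$.

Segal \cite[Proposition 1.1]{Seg} proved that the inclusion of $\cR$, by $(F,G)\mapsto 1+G/F$, in the space of based continuous maps $S^2\to S^2$ of degree $n$ induces isomorphisms of homotopy groups in dimensions less than $n$. Since $n\ge5$, the space $\cR$ is connected and $\pi_i(\cR)\cong\pi_{i+2}(S^2)$ for $1\le i\le4$. That is,
\begin{equation}
\label{groups}
	\pi_1(\cR)=\Z,\qquad \pi_2(\cR)=\pi_3(\cR)=\Z/2,\qquad \pi_4(\cR)=\Z/12 .
\end{equation}

The flows in the next proof, which multiply a numerator by an exponential modulo the denominator, are classical in the study of spaces of rational functions. For other flexibility properties of such spaces see Hanysz \cite{Han}.

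\begin{lemma}
\label{Rflexible}
The manifold $\cR$ is flexible.
\end{lemma}

\begin{proof}
For $0\le j<n$ consider the vector field
\[
	\dot F=0,\qquad \dot G=z^jG \bmod F.
\]
Its flow multiplies $G$ by the unit $\exp(tz^j)$ of the algebra $\C[z]/(F)$, so it is complete on $\cR$. As $G$ is a unit of this algebra, these fields span all tangent vectors with $\dot F=0$.

The polynomial $H=F+G$ is also monic of degree $n$ and coprime to $G$. Using $(H,G)$ as coordinates, we obtain in the same way complete fields spanning all tangent vectors with $\dot H=0$. The two families together span $T\cR$.
\end{proof}

The following lemma removes the obstructions coming from the finite groups in (\ref{groups}). Recall that $M=U(2)/D$.

\begin{lemma}
\label{selfmap}
There is a map $\beta\colon M\to M$, covered by a $D$-equivariant self-map of $U(2)$, with the following property. If a continuous map $T\colon M\to\cR$ induces the trivial homomorphism of fundamental groups, then $T\circ\beta\circ\beta$ is null-homotopic.
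\end{lemma}

\begin{proof}
By (\ref{action}), the self-map
\[
	(z_1,z_2,\lambda)\longmapsto
	\left(\frac{(z_1^{n+1},z_2^{n+1})}{|(z_1^{n+1},z_2^{n+1})|},\ \lambda^3\right)
\]
of $S^3\times S^1$ commutes with $\rho$ and $\sigma$. Let $\beta$ be the induced map of the closed oriented $4$-manifold $M$. Its degree $3(n+1)^2$ is divisible by $12$, so
\begin{equation}
\label{H4}
	\beta^*=0\quad\text{on } H^4(M;\Z/12).
\end{equation}
Since $n$ is odd, $H^1(L;\Z/2)=H^2(L;\Z/2)=0$. The Wang sequence then shows that $H^2(M;\Z/2)=0$ and that the restriction $H^3(M;\Z/2)\to H^3(L;\Z/2)$ is injective. The map $\beta$ sends the fiber $L=\delta^{-1}(1)$ to itself with the even degree $(n+1)^2$. Hence
\begin{equation}
\label{H3}
	\beta^*=0\quad\text{on } H^3(M;\Z/2).
\end{equation}

Lift $T$ to a map $\wt T$ into the universal covering of $\cR$. Choose a cell structure on $M$; in the following argument we may replace $\beta$ by a homotopic cellular map. As the target is simply connected and $H^2(M;\pi_2(\cR))=0$, we can deform $\wt T$ to be constant on the $2$-skeleton. The obstruction to making it constant on the $3$-skeleton is a class $o\in H^3(M;\pi_3(\cR))$. For $\wt T\circ\beta$ the corresponding class is $\beta^*o$, which vanishes by (\ref{H3}). So $\wt T\circ\beta$ is homotopic to a map which is constant on the $3$-skeleton. This map has an obstruction class in $H^4(M;\pi_4(\cR))$, and by (\ref{H4}) that class becomes zero after a second composition with $\beta$.
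\end{proof}

\smallskip
{\em Proof of Theorem \ref{extension}.}
For holomorphic maps $T\colon Z\to\cR$ and $c\colon Z\to\C^2$ write
\[
	Z(T,c)=\{(p,x)\in Z\times\C^2\colon T_p(x)=c(p)\}.
\]
Call the pair $(T,c)$ {\em admissible} if $c(p)$ is a regular value of $T_p$ for every $p\in Z$, and if the covering $Z(T,c)\to Z$ is isomorphic to $n$ copies of $Z^\sharp\to Z$. We shall construct an admissible pair, modify it so that $T$ is null-homotopic, and extend it to $\C^m$.

Let $Q(x)=(x_1^n+x_2^n,\,x_1^n-x_2^n)$. For $\gamma\in D$ we have
\[
	Q(\gamma^{-1}x)=\diag(1,\det\gamma)\,Q(x).
\]
Therefore the pair of forms
\[
	T^0_p(x)=\diag(1,\det g)\,Q(g^{-1}x),\qquad p=gD\in Z,
\]
is well defined. The equation $T^0_p(x)=(2,0)$ says that $\xi=g^{-1}x$ belongs to
\[
	\Gamma=\{\xi\in\C^2\colon\xi_1^n=\xi_2^n=1\}.
\]
The points of $\Gamma$ are regular points of $Q$, and the solutions form the covering $GL_2(\C)\times_D\Gamma\to Z$. The $D$-orbits in $\Gamma$ are the $n$ level sets of $\xi_1\xi_2$. Since $n$ is odd, each of them contains a point with $\xi_1=\xi_2$, and the stabilizer of this point is $\langle\sigma\rangle$. So the covering consists of $n$ copies of $Z^\sharp$.

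We now normalize $T^0$. The components $\alpha_1,\alpha_2\in\cO(Z)$ of $T^0_p(1,0)$ have no common zero. As $Z$ is Stein, there are $\gamma_1,\gamma_2\in\cO(Z)$ with $\gamma_1\alpha_1+\gamma_2\alpha_2=1$. Put $\kappa=\delta^{(n-1)/2}=(\det g)^{n-1}$ and
\[
	B=\begin{pmatrix}\gamma_1&\gamma_2\\-\kappa\alpha_2&\kappa\alpha_1\end{pmatrix},
	\qquad T^1=BT^0,\qquad c^1=B\begin{pmatrix}2\\0\end{pmatrix}.
\]
Then $\det B=\kappa$ and $T^1_p(1,0)=(1,0)$, so $(T^1,c^1)$ is admissible.

The resultant of a pair of binary forms of degree $n$ satisfies
\[
	\Res(A_1\circ T\circ A_2)=(\det A_1)^n(\det A_2)^{n^2}\Res(T)
\]
for $A_1,A_2\in GL_2(\C)$. Consequently
\[
	\Res(T^1_p)=(\det g)^{n(n-1)+n-n^2}\Res(Q)=\Res(Q)
\]
is independent of $p$. On the other hand, $\Res\colon\cR\to\C^*$ has winding number $n$ along a loop $(F,e^{i\theta}G)$, so it is injective on $\pi_1(\cR)=\Z$. It follows that $T^1$ is trivial on $\pi_1(Z)$.

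Let $r\colon Z\to M$ be the retraction given by the polar decomposition. The manifold $Z$ is Stein and homogeneous, so by (O1) there is a holomorphic map $b\colon Z\to Z$ homotopic to $\beta\circ\beta\circ r$. Set
\[
	T=T^1\circ b,\qquad c=c^1\circ b.
\]
By Lemma \ref{selfmap}, $T$ is null-homotopic. The covering $Z(T,c)$ is the pullback of $Z(T^1,c^1)$ by $b$. Both $\beta$ and $r$ have $D$-equivariant lifts, so the principal $D$-bundle $GL_2(\C)\to Z$ is isomorphic to its pullback by $b$. The same then holds for the associated covering with fiber $\Gamma$. Hence $(T,c)$ is admissible.

Being null-homotopic, $T$ extends to a continuous map $\C^m\to\cR$. By Lemma \ref{Rflexible} and (O2) it has a holomorphic extension $T\colon\C^m\to\cR$. By Cartan's theorem $c$ extends to an entire map $\C^m\to\C^2$. Define
\[
	\varphi(p,x)=\bigl(p,\ T_p(x)-c(p)\bigr).
\]
For $p$ in a compact set there is $C>0$ with $|T_p(x)|\ge C|x|^n$ for all $x$, so $\varphi$ is proper. Finally, $\varphi^{-1}(Z\times\{0\})=Z(T,c)$, and the remaining assertions follow from the admissibility of $(T,c)$.
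\qed

\section{Remarks and problems}
The homology in Theorem \ref{main} is necessarily torsion, for the following standard reason.

\begin{remark}
\label{transfer}
Let $\pi\colon\C^N\to Y$ be a proper holomorphic map of degree $d$ onto a complex manifold. Pulling back compactly supported cohomology and applying Poincar\'e duality gives a homomorphism $\pi^!\colon H_i(Y)\to H_i(\C^N)$ such that $\pi_*\pi^!$ is multiplication by $d$. Thus $d\cdot H_i(Y)=0$ for $i>0$. By Theorem \ref{main}, every odd prime occurs as the order of a homology class of such a manifold.
\end{remark}

We have not tried to minimize the dimension. The method needs many auxiliary variables, and it says nothing about surfaces or threefolds.

\begin{problem}
What is the least $N$ for which $\C^N$ has a smooth proper holomorphic image that is not biholomorphic to $\C^N$? Is there such an image for $N=2$?
\end{problem}

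Although the target $Y$ in Theorem \ref{main} is algebraic, the map $\pi$ is obtained from the Oka principle and from the limiting process in \S 3.

\begin{problem}
Let $Y_0$ be the hypersurface (\ref{Y0}). Is there a finite algebraic morphism $\C^{26+k}\to Y_0\times\C^k$ for some $k\ge0$?
\end{problem}

\end{document}
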